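\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{tikz}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HC}{\mathbb{H}_{\mathbb{C}}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\G}{\Gamma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem*{conjintro}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarkintro}{Remark}

\title[Convex cocompact groups in Yue's gap]{Complex hyperbolic convex cocompact groups\\ which lie in Yue's gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
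We construct convex cocompact subgroups of $\PU(2,1)$ which are not lattices and whose critical exponent is greater than $3$. This disproves the gap conjecture of Yue.

The first example is generated by four complex reflections of order $20$. Its diagram is a Hermitian analogue of the Coxeter diagrams of Lee--Marquis \cite{LM}. We deduce that every uniform lattice of $\PU(2,1)$ contains a convex cocompact free subgroup of critical exponent greater than $3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\C^{n,1}$ denote $\C^{n+1}$ with the Hermitian form
$$
\langle X,Y\rangle=X_1\overline{Y_1}+\dots+X_n\overline{Y_n}-X_{n+1}\overline{Y_{n+1}}.
$$
The \emph{complex hyperbolic space} $\HC^n$ is the set of negative lines of $\C^{n,1}$. In the chart $X_{n+1}=1$ it is the unit ball of $\C^n$, whose center we call $o$. We use the distance
$$
\cosh^2 d([X],[Y])=\frac{|\langle X,Y\rangle|^2}{\langle X,X\rangle\langle Y,Y\rangle},
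$$
for which the sectional curvature ranges over $[-4,-1]$ when $n\geq2$. The group of holomorphic isometries is $\PU(n,1)$.

\medskip

The \emph{critical exponent} of a discrete subgroup $\G$ of $\PU(n,1)$ is
$$
\delta(\G)=\inf\Big\{s>0\ \Big|\ \sum_{\gamma\in\G}e^{-s\,d(o,\gamma o)}<\infty\Big\}.
$$
It is at most $2n$, and it does not change on passing to a subgroup of finite index. The group $\G$ is \emph{convex cocompact} if it acts cocompactly on a non-empty closed convex subset of $\HC^n$. Equivalently, $\G$ is finitely generated and the orbit map $\gamma\mapsto\gamma o$ is a quasi-isometric embedding. In that case $\delta(\G)$ is the Hausdorff dimension of the limit set of $\G$ for the Carnot metric of $\partial\HC^n$ (see Corlette \cite{Cor}).

\medskip

The basic examples are the uniform lattices of $\PU(n,1)$, and those of the subgroups $\mathrm{U}(n-1,1)$ and $\mathrm{PO}(n,1)$. Their critical exponents are $2n$, $2n-2$ and $n-1$ respectively.

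How close to $2n$ can a convex cocompact group come without being a lattice? For real hyperbolic spaces, the exponents of such groups accumulate at the maximal value. For quaternionic hyperbolic spaces they do not: Corlette \cite{Cor} proved that a convex cocompact subgroup of $\mathrm{Sp}(n,1)$, $n\geq 2$, either is a lattice, of exponent $4n+2$, or has exponent at most $4n$. His proof is tied to property (T), which $\PU(n,1)$ does not have.

\medskip

More recently, Dey--Liu \cite{DL} found discrete subgroups of $\PU(n,1)$, for $n=2,3$, whose exponents are smaller than $2n$ but arbitrarily close to it. Those groups are not convex cocompact. For convex cocompact groups, Yue \cite{Yue} predicted a gap of width one. His conjecture is recorded among the open problems of Kapovich's survey \cite{Kap}.

\begin{conjintro}[Yue's gap conjecture]
Let $n\geq2$ and let $\G$ be a torsion-free convex cocompact subgroup of $\PU(n,1)$. Then either $\G$ is a uniform lattice, or $\delta(\G)\leq 2n-1$.
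\end{conjintro}

We show that the conjecture is false.

\begin{theointro}\label{thm:main}
There exists a torsion-free convex cocompact subgroup $\G$ of $\PU(2,1)$ which is not a lattice and satisfies $\delta(\G)>3$.
\end{theointro}

The construction resembles that of Lee--Marquis \cite{LM}. They start from a cocompact real reflection group whose Coxeter diagram consists of two Lann\'er diagrams joined by an edge, and they change its labels. The new group is no longer a lattice, but it acts convex cocompactly on a space which is read off from the signature of its Cosine matrix. For diagrams with an edge labeled $\infty$, they choose the corresponding entry so that the determinant vanishes.

We work with complex reflections. The diagram is
\begin{center}
\begin{tikzpicture}[thick]
\foreach \i in {1,2,3,4}{
  \node[draw,circle,inner sep=2pt] (n\i) at (1.8*\i,0) {$p$};
  \node at (1.8*\i,-0.7) {$R_{\i}$};}
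\draw (n1)--(n2);
\draw (n2)--(n3) node[midway,above]{$\infty$};
\draw (n3)--(n4);
\end{tikzpicture}
\end{center}
where each node stands for a reflection of order $p$ and each unlabeled edge for a braid relation. Each half of the diagram acts cocompactly on a complex line, and plays the role of a Lann\'er diagram. We choose the middle entry of the Gram matrix so that its signature is $(2,1,1)$. This defines a subgroup $\G_p$ of $\PU(2,1)$ (see Section~\ref{sec:groups}). The group $\G_{10}$ is a Deligne--Mostow lattice, and we increase the label.

\begin{theointro}\label{thm:cc}
For every even integer $p\geq20$, the following hold:
\begin{itemize}
\item the group $\G_p$ is the amalgamated product, over $(\Z/p\Z)^2$, of two central extensions of the $(2,3,p)$ triangle group by $\Z/p\Z$;
\item the group $\G_p$ is convex cocompact;
\item the limit set of $\G_p$ is not the whole sphere $\partial\HC^2$, so that $\G_p$ is not a lattice.
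\end{itemize}
\end{theointro}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:cc}, Selberg's lemma and the next result.

\begin{theointro}\label{thm:exponent}
The critical exponent of $\G_{20}$ is greater than $3$.
\end{theointro}

Here is an outline of the proofs. The two halves of the diagram preserve two orthogonal complex lines, and a tiling by equilateral triangles on each of them. First, we use the projections to these lines to carry out a Klein combination argument, which gives Theorem~\ref{thm:cc}. Second, we bound from below a sum over the vertices of the tiling, which is a computation in one complex variable. Third, we iterate this bound along the normal forms of the amalgamated product, as in the Perron--Frobenius theory of transfer operators. The Poincar\'e series then diverges at some $s>3$.

\medskip

The group $\G_{20}$ contains cocompact stabilizers of complex lines, but these are not needed for the conjecture to fail. Combining Theorem~\ref{thm:exponent} with work of Roblin \cite{Rob}, Wilton \cite{Wil} and Bowen \cite{Bow}, we obtain:

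\begin{theointro}\label{thm:free}
Every uniform lattice of $\PU(2,1)$ contains a convex cocompact free subgroup of critical exponent greater than $3$.
\end{theointro}

\begin{remarkintro}
Our results concern the case $n=2$. We do not decide whether Yue's bound holds for $n\geq3$, nor whether the exponents of convex cocompact non-lattice subgroups of $\PU(2,1)$ accumulate at $4$.
\end{remarkintro}

\begin{remarkintro}
The construction of complex hyperbolic reflection groups from Hermitian Gram matrices goes back to Mostow \cite{Mos}. Granier \cite{Gra} used complex reflections to obtain a convex cocompact subgroup of $\PU(2,1)$ whose limit set is a Menger curve.
\end{remarkintro}

\section{Complex reflection groups and Gram matrices}\label{sec:groups}

\subsection{The groups $\G_p$}

For an even integer $p\geq8$, we set
$$
\zeta=e^{2\pi i/p},\qquad c=\frac{1}{2\sin(\pi/p)},\qquad b=c^2-1>0 .
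$$
To the diagram of the introduction and to a number $\lambda\geq0$ we attach the matrix
$$
\begin{pmatrix}
1&c&0&0\\ c&1&-\lambda&0\\ 0&-\lambda&1&c\\ 0&0&c&1
\end{pmatrix}.
$$
The principal submatrix on the indices $1,4$ is the identity, and its Schur complement has eigenvalues $-b\pm\lambda$. So the signature is $(2,2,0)$, $(2,1,1)$ or $(3,1,0)$ according as $\lambda<b$, $\lambda=b$ or $\lambda>b$. We take $\lambda=b$. The matrix is then the Gram matrix of the following vectors of $\C^{2,1}$:
$$
n_1=(1,0,0),\qquad n_2=(c,0,\sqrt b),\qquad n_3=(0,c,\sqrt b),\qquad n_4=(0,1,0).
$$
Let $R_i\in\mathrm U(2,1)$ be the complex reflection
$$
R_i(X)=X+(\zeta-1)\langle X,n_i\rangle\, n_i .
$$
We use the same letter for its image in $\PU(2,1)$, and we define four subgroups of $\PU(2,1)$:
\begin{gather*}
\G_p=\langle R_1,R_2,R_3,R_4\rangle,\qquad K=\langle R_1,R_4\rangle,\\
G_1=\langle R_1,R_2,R_4\rangle,\qquad G_2=\langle R_1,R_3,R_4\rangle .
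\end{gather*}
In the ball coordinates $(z,w)=(X_1/X_3,X_2/X_3)$, we have $R_1(z,w)=(\zeta z,w)$ and $R_4(z,w)=(z,\zeta w)$. Hence $K\simeq(\Z/p\Z)^2$. The isometry $(z,w)\mapsto(w,z)$ conjugates $R_i$ to $R_{5-i}$. Every statement about $G_1$ and $z$ therefore has a counterpart about $G_2$ and $w$.

\subsection{The two halves of the diagram}

We identify the complex line $\{w=0\}$ with the unit disk $\D$. It has curvature $-4$, and for $z,v\in\D$ we write
\begin{equation}\label{eq:t}
t(z,v)=\sinh^2 d(z,v)=\frac{|z-v|^2}{(1-|z|^2)(1-|v|^2)} .
\end{equation}
An equilateral triangle of $\D$ with angles $2\pi/p$ has side length $r$, where
$$
\cosh r=\frac{\cos(\pi/3)}{\sin(\pi/p)}=c,\qquad \sinh^2 r=b .
$$
Since $t(0,\sqrt b/c)=b$, there is a tiling of $\D$ by such triangles in which $0$ and $\sqrt b/c$ are adjacent vertices. Let $V$ be its set of vertices. Distinct points of $V$ are at distance at least $r$. The orientation-preserving symmetries of the tiling form the $(2,3,p)$ triangle group $\Delta$. It acts transitively on $V$ and has the classical presentation
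\begin{equation}\label{eq:pres}
\Delta=\langle \rho_1,\rho_2\mid \rho_1\rho_2\rho_1=\rho_2\rho_1\rho_2,\ (\rho_1\rho_2)^3=1,\ \rho_1^p=1\rangle,
\end{equation}
where $\rho_1$ and $\rho_2$ are the rotations of angle $2\pi/p$ about $0$ and $\sqrt b/c$.

\medskip

The matrices $R_1,R_2,R_4$ act on $(X_1,X_3)$ by elements of $\mathrm U(1,1)$, and multiply $X_2$ by numbers of modulus $1$. Thus $G_1$ acts on $\D$, and the projection $(z,w)\mapsto z$ is $G_1$-equivariant.

\begin{proposition}\label{prop:half}
The action of $G_1$ on $\D$ has image $\Delta$, and its kernel is the central subgroup $\langle R_4\rangle$. In particular, this action is proper and cocompact, and the stabilizer of $0$ in $G_1$ is $K$.
\end{proposition}

\begin{proof}
The elements $R_1,R_2,R_4$ act on $\D$ as $\rho_1,\rho_2$ and the identity. The element $R_4$ is central because $n_4$ is orthogonal to $n_1$ and $n_2$. It suffices to check that $R_1$ and $R_2$ satisfy the relations \eqref{eq:pres} modulo $\langle R_4\rangle$.

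Restrict $R_1$ and $R_2$ to the plane $\{X_2=0\}$, where each has eigenvalues $1$ and $\zeta$. Since $(\zeta-1)^2c^2=-\zeta$, we get
$$
\operatorname{tr}(R_1R_2)=2+2(\zeta-1)+(\zeta-1)^2c^2=\zeta,\qquad \det(R_1R_2)=\zeta^2 .
$$
So $R_1R_2$ has eigenvalues $\zeta e^{\pm i\pi/3}$, and $(R_1R_2)^3=-\zeta^3$ on this plane. From $R_1^2=(1+\zeta)R_1-\zeta$ we get $\operatorname{tr}(R_1R_2R_1)=0$. Hence $(R_1R_2R_1)^2=-\zeta^3$ on this plane as well.

Both $R_1$ and $R_2$ fix $n_4$. Therefore $(R_1R_2R_1)^2=(R_1R_2)^3$ in $\mathrm U(2,1)$, which is equivalent to the braid relation. Finally, $(R_1R_2)^3$ acts on the ball by $(z,w)\mapsto(z,-\zeta^{-3}w)$. As $p$ is even, this map is $R_4^{p/2-3}$.
\end{proof}

\begin{remark}
For $p=10$ we have $b=c$, so that $R_2$ and $R_3$ also satisfy the braid relation. The group $\G_{10}$ is then the Deligne--Mostow lattice given by the action of the braid group on five points of weight $2/5$ (see \cite{DM}). It plays the role that Esselmann's groups play in \cite{LM}. This fact is not used below.
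\end{remark}

\section{Proof of Theorem \ref{thm:cc}}\label{sec:cc}

From now on $p\geq20$, so that $b>9$. In order to treat the ball and its boundary together, we consider non-zero vectors $X\in\C^{2,1}$ with $\langle X,X\rangle=-\epsilon$, where $\epsilon\in\{0,1\}$. We regard them up to scalars of modulus $1$, so that $\PU(2,1)$ acts on them. Put
$$
A(X)=|X_1|^2,\qquad B(X)=|X_2|^2,\qquad\text{so that}\quad |X_3|^2=\epsilon+A(X)+B(X),
$$
and define
$$
U_1=\{X\mid 2A(X)\leq\epsilon+B(X)\},\qquad U_2=\{X\mid 2B(X)\leq\epsilon+A(X)\}.
$$
In ball coordinates, these two conditions read $|z|^2\leq1/3$ and $|w|^2\leq1/3$. Whenever $|z|<1$, we have
\begin{equation}\label{eq:ratio}
t(z,0)=\frac{A(X)}{\epsilon+B(X)} .
\end{equation}

\begin{lemma}\label{lem:pingpong}
Let $X\in U_1$, let $z=X_1/X_3$ and let $g\in G_1\smallsetminus K$. Set $t=t(z,g^{-1}\cdot0)$. Then
$$
t>2,\qquad B(gX)=B(X),\qquad A(gX)=t\,(\epsilon+B(X)).
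$$
In particular $gX\in U_2$.
\end{lemma}

\begin{proof}
The group $G_1$ preserves $|X_2|$. The first ball coordinate of $gX$ is $g\cdot z$, and $t(g\cdot z,0)=t$. The formula for $A(gX)$ thus follows from \eqref{eq:ratio}.

Define $r_0>0$ by $\sinh^2r_0=1/2$. We have $d(0,z)\leq r_0$. By Proposition~\ref{prop:half}, the point $g^{-1}\cdot0$ lies in $V\smallsetminus\{0\}$, so $d(o,go)\geq r$. Since $\sinh r>3$, we obtain
\begin{equation}\label{eq:lower}
\sqrt t\ \geq\ \sinh\big(d(o,go)-r_0\big)\ \geq\ \sinh(r-r_0)\ >\ 3\sqrt{3/2}-\sqrt5\ >\ \sqrt2 . \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cc}]
Let $W=G_1*_KG_2$, which maps onto $\G_p$. We write $|\cdot|$ for the word length in $W$ with respect to $R_1,\dots,R_4$.

By Proposition~\ref{prop:half} and the \v{S}varc--Milnor lemma, $|g|$ is bounded above by an affine function of $d(o,go)$ for $g\in G_1$. Together with \eqref{eq:lower}, this gives a constant $\eta>0$ such that $t\geq e^{\eta|g|}$ for all $X$ and $g$ as in Lemma~\ref{lem:pingpong}. Consequently
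$$
\epsilon+A(gX)\geq e^{\eta|g|}\,(\epsilon+B(X))\qquad\text{for } X\in U_1,\ g\in G_1\smallsetminus K .
$$
The same inequality holds with $A$ and $B$ exchanged for $X\in U_2$ and $g\in G_2\smallsetminus K$.

\medskip

Any $\gamma\in W\smallsetminus K$ is a product $g_k\cdots g_1$ whose factors lie alternately in $G_1\smallsetminus K$ and in $G_2\smallsetminus K$. The vector $\hat o=(0,0,1)$ belongs to both $U_1$ and $U_2$. Applying the factors to it one at a time, we find that $\gamma\hat o\in U_1\cup U_2$ and that
$$
\cosh^2d(o,\gamma o)=1+A(\gamma\hat o)+B(\gamma\hat o)\geq e^{\eta(|g_1|+\dots+|g_k|)}\geq e^{\eta|\gamma|}.
$$
It follows that $W\to\G_p$ is an isomorphism and that the orbit map is a quasi-isometric embedding. This proves the first two items.

The orbit of $o$ lies in the closed set $\{|z|^2\leq1/3\}\cup\{|w|^2\leq1/3\}$. Hence the limit set misses the torus $|z|^2=|w|^2=1/2$, which proves the third item.
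\end{proof}

\section{Sums over the vertices of the tiling}

In this section and the next one, $p=20$.

\subsection{Two lemmas}

The first lemma lists the vertices that we shall use. For $1\leq k\leq17$, we set
$$
m_k=\frac{\sin(k\pi/20)}{\sin(\pi/20)}\geq 1 .
$$

\begin{lemma}\label{lem:vertices}
The set $V\smallsetminus\{0\}$ contains $17$ distinct orbits $O_1,\dots,O_{17}$ of the rotation $z\mapsto\zeta z$ such that $t(0,v)=b\,m_k^2$ and $d(0,v)\leq2r$ for all $v\in O_k$.
\end{lemma}

\begin{proof}
Let $v_k=\rho_2^k(0)$, and let $O_k$ be its orbit. The triangle with vertices $0$, $\sqrt b/c$, $v_k$ is isosceles. Its legs have length $r$, and its apex angle is $2\theta_k$, where $\theta_k=\min(k,20-k)\pi/20$. Let $\alpha_k$ be its base angle. In curvature $-4$ we have
$$
\sinh d(0,v_k)=\sinh(2r)\sin\theta_k=\sqrt b\,m_k,\qquad \cot\alpha_k=\cosh(2r)\tan\theta_k .
$$
By the first formula, the only orbits that might coincide are $O_k$ and $O_{20-k}$ for $3\leq k\leq9$. The points $v_k$ and $v_{20-k}$ have arguments $\pm\alpha_k$. The point $v_2$ is the mirror image of $0$ in the opposite side of a tile, so $\alpha_2=\pi/20$. By the second formula, $0<2\alpha_k<2\pi/20$ for $3\leq k\leq9$. Hence $O_k\neq O_{20-k}$.
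\end{proof}

The second lemma estimates the contribution of one orbit.

\begin{lemma}\label{lem:mean}
Let $z,v\in\D$ be such that $a=t(z,0)\leq1/2$ and $\beta=t(v,0)\geq9$. Set
$$
M_\sigma=\frac1{20}\sum_{j=0}^{19}t(z,\zeta^jv)^{-\sigma}.
$$
Then
$$
M_{3/2}\geq0.997\,\beta^{-3/2}\Big(1+0.65\,a+\frac{2a}{\beta}\Big),\qquad
M_{5/2}\geq0.97\,\beta^{-5/2}\,(1+3.65\,a).
$$
\end{lemma}

\begin{proof}
Let $u=z/v$ and $y=|u|^2$. By \eqref{eq:t},
$$
t(z,\zeta^jv)=\beta\,(1+a)\,|1-\zeta^{-j}u|^2,\qquad y=\frac{a}{1+a}\Big(1+\frac1\beta\Big),\qquad 1-y=\frac{1-a/\beta}{1+a}.
$$
In particular $a/(1+a)\leq y\leq10/27$, and so $|u|^{20}<1/20000$.

\medskip

First, we compare the mean over the roots of unity with the mean over the circle. Let $\sigma\in\{3/2,5/2\}$ and write $(1-x)^{-\sigma}=\sum_{l\geq0}q_lx^l$. The ratios $q_{l+1}/q_l=(l+\sigma)/(l+1)$ decrease with $l$, so $q_{l+n}\leq q_lq_n$. The $n$-th Fourier coefficient of the function $\theta\mapsto|1-e^{i\theta}u|^{-2\sigma}$ has modulus
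$$
\varphi_n=\sum_{l\geq0}q_l\,q_{l+|n|}\,|u|^{2l+|n|}\ \leq\ q_{|n|}\,|u|^{|n|}\,\varphi_0 .
$$
Averaging over the $20$-th roots of unity keeps only the indices $n\in20\Z$. With $\tau=q_{20}|u|^{20}$, we get
$$
\frac1{20}\sum_{j=0}^{19}|1-\zeta^{-j}u|^{-2\sigma}\ \geq\ \kappa_\sigma\,\varphi_0,\qquad\text{where}\quad \kappa_\sigma=1-2\sum_{l\geq1}\tau^l .
$$
The coefficient $q_{20}$ increases with $\sigma$. It equals $21$ for $\sigma=2$ and $231$ for $\sigma=3$. Therefore $\kappa_{3/2}\geq0.997$ and $\kappa_{5/2}\geq0.97$.

\medskip

Second, we estimate $\varphi_0={}_2F_1(\sigma,\sigma;1;y)$. Euler's transformation gives
$$
\varphi_0=(1-y)^{1-2\sigma}\,{}_2F_1(1-\sigma,1-\sigma;1;y)\ \geq\ (1-y)^{1-2\sigma}\big(1+(\sigma-1)^2y\big),
$$
because the coefficients of the last hypergeometric series are squares. Altogether,
$$
M_\sigma\ \geq\ \kappa_\sigma\,\beta^{-\sigma}\,(1+a)^{\sigma-1}\Big(1+(\sigma-1)^2\frac{a}{1+a}\Big)\Big(1-\frac a\beta\Big)^{1-2\sigma}.
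$$

\medskip

Finally, we bound the three factors which depend on $a$. For $\sigma=3/2$, the last one is at least $1+2a/\beta$. The product of the other two is $(1+1.25a)/\sqrt{1+a}$. This is at least $1+0.65a$, since for $0\leq a\leq1/2$,
$$
(1+1.25a)^2-(1+a)(1+0.65a)^2=a\,(0.2-0.16a-0.4225a^2)\geq0 .
$$
For $\sigma=5/2$, the last factor is at least $1$. The product of the other two is
$$
\sqrt{1+a}\,(1+3.25a)\geq(1+0.4a)(1+3.25a)\geq1+3.65a . \qedhere
$$
\end{proof}

\subsection{The main inequality}

Let $V_0=O_1\cup\dots\cup O_{17}$. It consists of $340$ vertices.

\begin{proposition}\label{prop:sum}
If $z\in\D$ satisfies $t(z,0)\leq1/2$, then
$$
\sum_{v\in V_0}\Big(t(z,v)^{-3/2}+t(z,v)^{-5/2}\Big)\ \geq\ 1.01\,\big(1+t(z,0)\big).
$$
\end{proposition}

\begin{proof}
Put $a=t(z,0)$. By Appendix~\ref{app}, we have
\begin{equation}\label{eq:numbers}
20\,b^{-3/2}>0.714,\qquad b^{-1}>0.108,\qquad \sum_{k=2}^{17}m_k^{-3}>0.316 .
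\end{equation}
We apply Lemma~\ref{lem:mean} to each orbit $O_k$, with $\beta=b\,m_k^2$. For $k=1$ we use both estimates, and we note that $0.65+2/b>0.86$. For $k\geq2$ we keep only the exponent $3/2$, and we drop the term $2a/\beta$. The sum is thus at least
$$
0.714\,\Big(0.997\,(1+0.86a)+0.97\cdot0.108\,(1+3.65a)+0.997\cdot0.316\,(1+0.65a)\Big).
$$
The expression in the large parentheses is at least $1.416+1.444a$, and $0.714\cdot1.416>1.01$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:exponent}}

We keep the notation of Section~\ref{sec:cc}. For each $v\in V_0$, choose an element $g_v\in G_1$ with $g_v\cdot v=0$. Let $T_1$ be the set of these elements, and let $T_2\subset G_2$ be the conjugate of $T_1$ by $(z,w)\mapsto(w,z)$. The elements of $T_i$ represent distinct non-trivial cosets in $K\backslash G_i$, and each of them moves $o$ by at most $2r$.

For a non-zero isotropic vector $X$, we define
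$$
F(X)=\frac{A(X)+B(X)}{\max\big(A(X),B(X)\big)^{5/2}} .
$$
Since $A(X)+B(X)=|X_3|^2$, we have
\begin{equation}\label{eq:Fbound}
F(X)\leq2^{5/2}\,|X_3|^{-3}.
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $i\in\{1,2\}$ and let $X\in U_i$ be isotropic. Then $\sum_{g\in T_i}F(gX)\geq1.01\,F(X)$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $i=1$. Let $z=X_1/X_3$ and $B=B(X)$. By \eqref{eq:ratio} with $\epsilon=0$, we have $t(z,0)\leq1/2$ and
$$
F(X)=B^{-3/2}\,\big(1+t(z,0)\big).
$$
Let $v\in V_0$ and $t=t(z,v)$. Lemma~\ref{lem:pingpong} gives $B(g_vX)=B$ and $A(g_vX)=tB>B$. Hence
$$
F(g_vX)=B^{-3/2}\,\big(t^{-3/2}+t^{-5/2}\big),
$$
and the lemma follows from Proposition~\ref{prop:sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
For $k\geq1$, let $E_k$ be the set of products $g_k\cdots g_1$ with $g_j\in T_1$ for odd $j$ and $g_j\in T_2$ for even $j$. By Theorem~\ref{thm:cc} and the normal form theorem for amalgamated products, distinct words give distinct elements of $\G_{20}$. In particular, the sets $E_k$ are pairwise disjoint.

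The isotropic vector $X^0=(0,1,1)$ lies in $U_1$, and $F(X^0)=1$. By Lemma~\ref{lem:pingpong}, its successive images under the letters of such a word lie alternately in $U_2$ and in $U_1$. Applying Lemma~\ref{lem:transfer} $k$ times, we get
\begin{equation}\label{eq:growth}
\sum_{\gamma\in E_k}F(\gamma X^0)\geq1.01^k .
\end{equation}

We now compare $F(\gamma X^0)$ with $d(o,\gamma o)$ for $\gamma\in E_k$. In $\gamma^{-1}=g_1^{-1}\cdots g_k^{-1}$, the factor which acts last belongs to $G_1\smallsetminus K$. So $\gamma^{-1}\hat o\in U_2$, which means that the point $\gamma^{-1}o=(z,w)$ satisfies $|w|^2\leq1/3$. Therefore
$$
|(\gamma X^0)_3|=|\langle X^0,\gamma^{-1}\hat o\rangle|=|1-w|\,\cosh d(o,\gamma o)\geq\tfrac12\Big(1-\tfrac1{\sqrt3}\Big)e^{d(o,\gamma o)} .
$$
By \eqref{eq:Fbound} and \eqref{eq:growth}, there is a constant $C>0$ such that for all $k\geq1$,
$$
\sum_{\gamma\in E_k}e^{-3\,d(o,\gamma o)}\geq C\cdot1.01^k .
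$$
Let $s=3+\log(1.01)/(2r)$. Since $d(o,\gamma o)\leq2rk$ on $E_k$, each set $E_k$ contributes at least $C$ to the series $\sum_\gamma e^{-s\,d(o,\gamma o)}$. This series therefore diverges, and $\delta(\G_{20})\geq s>3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Selberg's lemma, $\G_{20}$ has a torsion-free subgroup $\G$ of finite index. It is convex cocompact, and it has the same limit set and the same critical exponent as $\G_{20}$. We conclude by Theorems~\ref{thm:cc} and~\ref{thm:exponent}.
\end{proof}

\section{Proof of Theorem \ref{thm:free}}

We use the following three results.

\begin{theorem}[Roblin \cite{Rob}]\label{thm:roblin}
Let $\G$ be a non-elementary discrete group of isometries of a proper $\mathrm{CAT}(-1)$ space. If $N$ is a normal subgroup of $\G$ and $\G/N$ is amenable, then $\delta(N)=\delta(\G)$.
\end{theorem}

\begin{theorem}[Wilton \cite{Wil}]\label{thm:wilton}
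Every finitely generated subgroup of a limit group is a retract of a subgroup of finite index. In particular, it is undistorted.
\end{theorem}

\begin{theorem}[Bowen \cite{Bow}]\label{thm:bowen}
Let $\Lambda$ be a uniform lattice of a Lie group $G$, endowed with a left-invariant Riemannian metric. Let $H<G$ be a free group with a finite basis $S$, and let $\varepsilon>0$. Then there exist a map $\phi:H\to G$ and a subgroup $H'<H$ of finite index such that:
\begin{itemize}
\item the distance from $\phi(hs)$ to $\phi(h)s$ is at most $\varepsilon$ for all $h\in H$ and $s\in S\cup S^{-1}$;
\item the restriction of $\phi$ to $H'$ is a homomorphism with values in $\Lambda$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{prop:free}
The group $\G_{20}$ contains a convex cocompact free subgroup $H$ with $\delta(H)>3$.
\end{proposition}

\begin{proof}
Let $\G$ be a torsion-free subgroup of finite index of $\G_{20}$. It acts cocompactly on the Bass--Serre tree of $G_1*_KG_2$, with trivial edge stabilizers. By Proposition~\ref{prop:half}, $\G$ is the free product of a finitely generated free group and of finitely many closed orientable surface groups. In particular, it is a limit group.

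Choose a homomorphism $\G\to\Z$ which is non-trivial on each surface factor, and let $N$ be its kernel. Subgroups of infinite index in surface groups are free, so $N$ is free by Kurosh's theorem. By Theorems~\ref{thm:roblin} and~\ref{thm:exponent}, we have $\delta(N)>3$.

Write $N$ as an increasing union of finitely generated non-elementary subgroups $N_k$. We recall Sullivan's argument that $\delta(N_k)\to\delta(N)$. A non-elementary discrete group admits a conformal probability measure on $\partial\HC^2$ whose dimension is its critical exponent, and it admits none of smaller dimension (see \cite{Sul,Cor}). A weak limit of such measures for the groups $N_k$ is conformal for $N$, of dimension $\lim\delta(N_k)$. Hence $\lim\delta(N_k)\geq\delta(N)$.

We take $H=N_k$ with $k$ large. By Theorem~\ref{thm:wilton}, $H$ is undistorted in $\G$, so it is convex cocompact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
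Let $\Lambda$ be a uniform lattice of $\PU(2,1)$, and let $H$ be given by Proposition~\ref{prop:free}. We now write $|\cdot|$ for the word length in $H$. Fix a large integer $L$. If we apply Theorem~\ref{thm:bowen} with $\varepsilon$ small enough in terms of $L$, then
\begin{equation}\label{eq:local}
\big|\,d(\phi(h)o,\phi(h')o)-d(ho,h'o)\,\big|\leq1\qquad\text{whenever } |h^{-1}h'|\leq L .
\end{equation}
So the map $h\mapsto\phi(h)o$ sends the geodesics of the Cayley tree of $H$ to $L$-local quasi-geodesics, with constants independent of $L$. For $L$ large, the local-to-global principle in Gromov-hyperbolic spaces shows that this map is a quasi-isometric embedding. Hence $\phi$ is injective on $H'$, and $\phi(H')$ is a convex cocompact free subgroup of $\Lambda$.

It remains to estimate its exponent. Cut the geodesic from $1$ to $h$ into at most $|h|/L+1$ pieces of length at most $L$. By the Morse lemma, the images of the cut points under the orbit map of $H$ lie within a uniformly bounded distance of the segment $[o,ho]$. For $L$ large they occur along it in order, up to a bounded error. Adding the inequalities \eqref{eq:local} over the pieces and using $\phi(1)=1$, we obtain
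$$
d(o,\phi(h)o)\leq d(o,ho)+C_1\Big(\frac{|h|}{L}+1\Big)\leq\Big(1+\frac{C_2}{L}\Big)\,d(o,ho)+C_2,
$$
where $C_1$ and $C_2$ depend only on $H$ and its basis. Therefore $\delta(\phi(H'))\geq\delta(H)/(1+C_2/L)$, which exceeds $3$ when $L$ is large.
\end{proof}

\appendix

\section{The table of numerical values}\label{app}

For $p=20$ we have $\sin(\pi/20)=0.1564344\dots$, so that $9.215<b<9.216$ and $b^{3/2}<27.98$. This gives the first two inequalities of \eqref{eq:numbers}. For the third one, we use $m_k=m_{20-k}$ and Table~\ref{table}:
$$
\sum_{k=2}^{17}m_k^{-3}=m_2^{-3}+2\sum_{k=3}^{9}m_k^{-3}+m_{10}^{-3}\geq0.1297+2\cdot0.0914+0.0038=0.3163 .
$$

\begin{table}[ht!]
\centering
\small
\begin{tabular}{c|ccccccccc}
$k$&2&3&4&5&6&7&8&9&10\\ \hline
$m_k\leq$&1.9754&2.9022&3.7575&4.5202&5.1717&5.6958&6.0797&6.3138&6.3925\\
$m_k^{-3}\geq$&0.1297&0.0409&0.0188&0.0108&0.0072&0.0054&0.0044&0.0039&0.0038
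\end{tabular}
\medskip
\caption{Bounds for $m_k=\sin(k\pi/20)/\sin(\pi/20)$}\label{table}
\end{table}

\end{document}
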